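# A descent principle for the universal coarse $K$-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the universal coarse $K$-theory of Bunke and Cisinski to a coarse homology theory with values in $G$-equivariant non-commutative motives. We prove a descent principle for it which allows infinite stabilizers and does not use infinite products. For all linear groups and all elementary amenable groups it follows that the part of the theory induced from finite subgroups is a direct summand. Hence the assembly map for the family of finite subgroups is split injective for every localizing invariant and all coefficients. No finiteness condition on the group or its classifying space is needed.

## 1 Introduction

This paper refines the universal coarse $K$-theory and uses the refinement to split assembly maps.

For a group $G$ and an additive category $\mathbf A$, Bunke and Cisinski [BC] define a functor
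$$\mathrm{UK}\mathcal X^G_{\mathbf A}:G\mathbf{BornCoarse}\to\mathcal M_{loc}$$
by applying the universal localizing invariant $\mathcal U_{loc}$ of [BGT] to bounded complexes of equivariant controlled $\mathbf A$-objects. Their main theorem says that it is an equivariant coarse homology theory. They propose it as a tool for the motivic isomorphism conjecture of Balmer–Tabuada [BT]. They also remark that the descent principle does not seem to apply to it, since that principle relies on $K$-theory commuting with products.

The purpose of the descent principle is to split the assembly map
$$\operatorname*{colim}_{G/H\in G_{\mathbf{Fin}}\mathbf{Orb}}F(\mathbf C_{hH})\to F(\mathbf C_{hG})\ .\tag{1.1}$$
Here $F$ is a localizing invariant, $\mathbf C$ is a stable $\infty$-category with $G$-action, and $\mathbf{Fin}$ is the family of finite subgroups. For $F=K$ the method was developed in [CP], [RTY], [Ka], [BEKW2] and [BCKW]. It splits (1.1) for groups with an equivariant form of finite decomposition complexity, and for finitely generated linear groups, *provided that $E_{\mathbf{Fin}}G$ has a finite-dimensional model* [BEKW2, Cor. 1.14 and 2.11]. More recently, $\mathcal U_{loc}$ was shown to preserve countable products [RSW] and all products [Ef]. This addresses the obstacle noticed in [BC], but not the hypothesis on $E_{\mathbf{Fin}}G$.

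We work in the category $\mathcal M_G$ of $G$-equivariant motives. Let $L$ be a normal subgroup of $G$, and let $\mathbf B$ be a pointed category with finite coproducts and a $G$-action. In Section 3 we define a functor $\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}:G\mathbf{BornCoarse}\to\mathcal M_G$.

**Theorem 1.1** (Theorem 3.4). *The functor $\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}$ is an equivariant coarse homology theory.*

The main theorem of [BC] follows by taking $\mathbf B=\mathbf A$ and $L=G$ and forgetting the action on the values.

A family of subgroups $\mathcal F$ gives a morphism $P_{\mathcal F}\to\mathbb 1$ in $\mathcal M_G$, the motive of $E_{\mathcal F}G\to *$. We call $(G,\mathcal F)$ *split* if this morphism has a left inverse. In Section 4 we deduce a descent principle from Theorem 1.1.

**Theorem 1.2** (Theorem 4.5). *Let $G$ be finitely generated. Assume that $E_{\mathcal F}G$ has a finite-dimensional model, and that there is a $G$-set of finite $\mathcal F$-dimension (Definition 4.2) in which every member of $\mathcal F$ fixes a point. Then $(G,\mathcal F)$ is split.*

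Let $\mathcal G$ be the smallest class of groups which is closed under subgroups, extensions and directed unions, and which contains:

1. the groups $\mathrm{GL}_n(k)$ for all fields $k$;
2. the groups all of whose wreath products with finite groups satisfy the $K$-theoretic Farrell–Jones conjecture with coefficients in stable $\infty$-categories.

Our main result is the following.

**Theorem 1.3** (Theorem 5.9 and Corollary 5.10). *For every $G$ in $\mathcal G$ the pair $(G,\mathbf{Fin})$ is split. Consequently:*

1. *The coarse homology theory $P_{\mathbf{Fin}}\otimes\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}$ is a direct summand of $\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}$.*
2. *The map (1.1) has a left inverse for every $\mathbf C$ and every localizing invariant $F$, including $F=\mathcal U_{loc}$.*

*The class $\mathcal G$ contains all linear groups over commutative rings, all subgroups of virtually connected Lie groups, and all elementary amenable groups.*

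**Example 1.4.** The group $G=\mathrm{SL}_3(\mathbb Z[x])$ contains a free abelian group of infinite rank, so $E_{\mathbf{Fin}}G$ has no finite-dimensional model. The Farrell–Jones conjecture is not known for it either, as far as we are aware. By Theorem 1.3, the map
$$H^G_*(E_{\mathbf{Fin}}G;\mathbf K_R)\to K_*(R[G])$$
is split injective for every ring or ring spectrum $R$. The same holds for every subgroup of $\mathrm{GL}_n(\mathbb C)$. To our knowledge this is new even for $R=\mathbb Z$.

**Remark 1.5.** The hypothesis on $E_{\mathbf{Fin}}G$ disappears for two reasons. First, Theorem 1.2 allows infinite stabilizers, so it applies to the action of a linear group on a building which is not locally finite. Second, being split is a vanishing condition. It can therefore be checked on the stabilizers one at a time, without any uniformity.

**Remark 1.6.** Several ideas come from operator $K$-theory. Split pairs correspond to Kasparov's $\gamma$-element in the formulation of Meyer–Nest [MN]; compare also [EM]. Coefficients given by functions on a $G$-set go back to Higson [Hi], and buildings were used by Kasparov–Skandalis [KS]. The reduction by valuations follows [AS] and [GHW]; the latter proves the Baum–Connes analogue of our theorem for linear groups. Definition 4.2 is modelled on dynamic asymptotic dimension [GWY] and finite $\mathcal F$-amenability [Ba].

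**Remark 1.7.** We prove no surjectivity statement, and we do not recover all groups of finite decomposition complexity treated in [BEKW2]. The deep results of [Ef] are used only for the second kind of generators of $\mathcal G$.

## 2 The universal invariant of categories with a group action

### 2.1 Equivariant motives

Let $\mathbf{Cat}^{perf}_\infty$ be the $\infty$-category of small idempotent complete stable $\infty$-categories, and put $\mathbf{Cat}_G:=\mathrm{Fun}(BG,\mathbf{Cat}^{perf}_\infty)$. A cofibre sequence in $\mathbf{Cat}_G$ is *exact* if its first functor is fully faithful. A *localizing invariant* is a functor to a presentable stable $\infty$-category which preserves zero and filtered colimits and turns exact sequences into fibre sequences.

There is a localizing invariant
$$\mathcal U_G:\mathbf{Cat}_G\to\mathcal M_G$$
through which every other one factors, by an essentially unique colimit-preserving functor [Ef, Sec. 6]. For trivial $G$ this is $\mathcal U_{loc}$. The tensor product of $\mathbf{Cat}_G$ preserves exact sequences and filtered colimits in each variable. Hence it descends to a presentably symmetric monoidal structure on $\mathcal M_G$, with unit $\mathbb 1=\mathcal U_G(\mathbf{Sp}^\omega)$.

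The functor $\mathcal U_G$ preserves direct sums. For morphisms $\iota,\Phi$ in $\mathbf{Cat}_G$ we thus have the Eilenberg swindle
$$\Phi\simeq\iota\oplus\Phi\quad\Longrightarrow\quad\mathcal U_G(\iota)\simeq0\ .\tag{2.1}$$

The following functors preserve filtered colimits and exact sequences, and therefore descend to motives, together with the adjunctions between them:

1. the symmetric monoidal restriction $\phi^*$ along a group homomorphism $\phi$, written $\mathrm{Res}_H$ for the inclusion of a subgroup $H$;
2. the left adjoint $\mathrm{Ind}_H$ of $\mathrm{Res}_H$, whose underlying category is a sum indexed by $G/H$;
3. the colimit $(-)_{hG}$ over $BG$.

For the last item, recall that $\mathbf C_{hG}$ is generated by the objects of $\mathbf C$, and that
$$\mathrm{map}_{\mathbf C_{hG}}(c,c')\simeq\bigoplus_{g\in G}\mathrm{map}_{\mathbf C}(c,gc')\ .\tag{2.2}$$

For a $G$-set $Z$ put $[Z]:=\mathcal U_G(\bigoplus_Z\mathbf{Sp}^\omega)$. This construction preserves coproducts and filtered colimits of $G$-sets. We have $[G/H]\otimes-\simeq\mathrm{Ind}_H\mathrm{Res}_H$, and hence
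$$\mathrm{map}([G/H]\otimes M,M')\simeq\mathrm{map}(\mathrm{Res}_HM,\mathrm{Res}_HM')\ .\tag{2.3}$$
We extend $[-]$ by colimits from the orbit category $G\mathbf{Orb}$ to its presheaves, and thus to $G$-CW-complexes. The extension commutes with $\phi^*$, because it does so on orbits.

### 2.2 Split families

Let $\mathcal F$ be a family of subgroups of $G$. An *$\mathcal F$-set* is a $G$-set with stabilizers in $\mathcal F$. We set
$$P_{\mathcal F}:=[E_{\mathcal F}G]\simeq\operatorname*{colim}_{G/H\in G_{\mathcal F}\mathbf{Orb}}[G/H]\ ,\qquad N_{\mathcal F}:=\mathrm{Cofib}(P_{\mathcal F}\to\mathbb 1)\ .$$
For $\phi:G'\to G$ let $\phi^*\mathcal F$ consist of the subgroups whose image lies in $\mathcal F$. We write $\mathcal F|_H$ if $\phi$ is the inclusion of $H$. Then $\phi^*P_{\mathcal F}\simeq P_{\phi^*\mathcal F}$ over $\mathbb 1$. In particular $\mathrm{Res}_HN_{\mathcal F}\simeq0$ for $H$ in $\mathcal F$. It follows that
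$$N_{\mathcal F}\otimes[Z]\simeq0\ \text{ for all $\mathcal F$-sets }Z\ ,\qquad N_{\mathcal F}\otimes P_{\mathcal F}\simeq0\ .\tag{2.4}$$

**Definition 2.1.** The pair $(G,\mathcal F)$ is *split* if $P_{\mathcal F}\to\mathbb 1$ has a left inverse.

We abbreviate $P:=P_{\mathcal F}$ and $N:=N_{\mathcal F}$.

**Lemma 2.2.** *The pair $(G,\mathcal F)$ is split if and only if $\mathrm{map}(N,P)\simeq0$.*

*Proof.* If the mapping spectrum vanishes, then so does the boundary map $N\to\Sigma P$, and the pair is split.

Conversely, a left inverse yields a section $\sigma:N\to\mathbb 1$ of $\mathbb 1\to N$. The latter becomes an equivalence after tensoring with $N$, by (2.4). So $\sigma\otimes N$ is an equivalence. For any $f:N\to\Sigma^iP$, the composition $f\circ(\sigma\otimes N)$ factors through $N\otimes\Sigma^iP\simeq0$. Hence $f\simeq0$. ∎

**Proposition 2.3.**

1. *If $(G,\mathcal F)$ is split, then so is $(G',\phi^*\mathcal F)$ for every $\phi:G'\to G$.*
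2. *Let $\mathcal F\subseteq\mathcal F'$. If $(G,\mathcal F')$ is split and $(H,\mathcal F|_H)$ is split for all $H$ in $\mathcal F'$, then $(G,\mathcal F)$ is split.*
3. *If $(G,\mathcal F_1)$ and $(G,\mathcal F_2)$ are split, then so is $(G,\mathcal F_1\cap\mathcal F_2)$.*
4. *If $G$ is a directed union of subgroups $G_i$ and all $(G_i,\mathcal F|_{G_i})$ are split, then $(G,\mathcal F)$ is split.*

*Proof.* For 1, apply $\phi^*$ to a left inverse.

For 2, put $P':=P_{\mathcal F'}$. By (2.3) and Lemma 2.2,
$$\mathrm{map}(P'\otimes N,P)\simeq\lim_{G/H\in(G_{\mathcal F'}\mathbf{Orb})^{op}}\mathrm{map}([G/H]\otimes N,P)\simeq0\ .$$
By (2.4) for $\mathcal F'$, the map $P'\otimes P\to P$ is an equivalence. Thus the fibre sequence $P'\otimes P\to P'\to P'\otimes N$ has trivial boundary map, and its first map has a left inverse. So has $P'\to\mathbb 1$. The composition of these two maps is equivalent to $P\to\mathbb 1$.

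Assertion 3 follows from 1 and 2, with $\mathcal F'=\mathcal F_1$.

In 4, the colimit of the $G$-sets $G/G_i$ is a point. Hence $\mathrm{map}(N,P)\simeq\lim_i\mathrm{map}([G/G_i]\otimes N,P)$, which vanishes by (2.3) and Lemma 2.2. ∎

### 2.3 Categories with finite coproducts

A *coefficient category* is an essentially small ordinary category with a zero object and finite coproducts. Functors between such categories are required to preserve finite coproducts.

For a coefficient category $\mathbf B$, let $\mathrm{St}(\mathbf B)$ be the category of compact objects in the stabilization of the sifted cocompletion $\mathcal P_\Sigma(\mathbf B)$. It is generated by $\mathbf B$, and it is the universal object of $\mathbf{Cat}^{perf}_\infty$ receiving a functor from $\mathbf B$ which preserves finite coproducts. So $\mathrm{St}$ preserves filtered colimits and direct sums.

Let $a,b$ be objects of $\mathbf B$. For a finite pointed set $J$, write $J\wedge b$ for the coproduct of copies of $b$ indexed by the non-base points.

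**Lemma 2.4.** *The spectrum $\mathrm{map}_{\mathrm{St}(\mathbf B)}(a,b)$ is the spectrum associated with the $\Gamma$-set $J\mapsto\mathrm{Hom}_{\mathbf B}(a,J\wedge b)$.*

*Proof.* The category $\mathcal P_\Sigma(\mathbf B)$ is pointed, and $\mathrm{Map}(a,-)$ preserves sifted colimits in it. The mapping spectrum is therefore associated with the prespectrum
$$\mathrm{Map}(a,\Sigma^ib)\simeq\mathrm{Map}(a,|S^i_\bullet\wedge b|)\simeq|\mathrm{Hom}_{\mathbf B}(a,S^i_\bullet\wedge b)|\ .\qquad∎$$

In particular, $\mathrm{St}$ preserves fully faithful functors. We will also use that the passage from $\Gamma$-sets to spectra preserves filtered colimits.

**Example 2.5.** For the category $\mathbf F_*$ of finite pointed sets we get $\mathrm{St}(\mathbf F_*)\simeq\mathbf{Sp}^\omega$. For an additive category $\mathbf A$, Lemma 2.4 gives the Eilenberg–MacLane spectrum of $\mathrm{Hom}_{\mathbf A}(a,b)$. So the canonical functor $\mathrm{St}(\mathbf A)\to\mathrm{Idem}(\mathbf{Ch}^b(\mathbf A)_\infty)$ is fully faithful on generators, and hence an equivalence.

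## 3 A coarse homology theory with values in equivariant motives

### 3.1 Coarse homology theories

We use the language of [BEKW1] and [BC]. A $G$-bornological coarse space is a $G$-set with an invariant bornology and a coarse structure in which invariant entourages are cofinal. Thickenings $U[B]$ of bounded sets must be bounded. Morphisms are equivariant, controlled and proper. The space $X\otimes Y$ carries the structures generated by products. In a symbol like $Z_{min,max}$, the first index refers to the coarse structure and the second to the bornology.

A *big family* $\mathcal Y=(Y_j)$ in $X$ is a filtered family of invariant subsets such that each thickening of a member lies in a member. For a functor $E$ to a cocomplete stable $\infty$-category, let $E(X,\mathcal Y)$ be the cofibre of $\operatorname{colim}_jE(Y_j)\to E(X)$. Then $E$ is an *equivariant coarse homology theory* if it has the following properties.

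1. *Coarse invariance:* $E(\{0,1\}_{max,max}\otimes X)\to E(X)$ is an equivalence.
2. *Excision:* $E(X',X'\cap\mathcal Y)\to E(X,\mathcal Y)$ is an equivalence for every invariant subspace $X'$ which contains some $X\setminus Y_j$.
3. *Vanishing on flasques:* $E(X)\simeq0$ if $X$ has an endomorphism $f$ close to the identity such that $\bigcup_n(f^n\times f^n)(U)$ is an entourage for each entourage $U$, and such that for each bounded $B$ some $f^n(X)$ misses $GB$.
4. *$u$-continuity:* $E(X)\simeq\operatorname{colim}_UE(X_U)$. Here $U$ runs over the invariant entourages, and $X_U$ has the coarse structure generated by $U$.

### 3.2 $X$-controlled $\mathbf B$-objects

Let $\mathbf B$ be a coefficient category with a strict $G$-action, and let $X$ be a $G$-bornological coarse space.

**Definition 3.1.** An *$X$-controlled $\mathbf B$-object* $M$ is a family $(M_i)_{i\in I}$ in $\mathbf B$ together with a map $p:I\to X$ under which bounded sets have finite preimages.

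We say that $M_i$ is placed at $p(i)$. We write $|M|:=\coprod_iM_i$, formed in the Ind-completion of $\mathbf B$. For a subset $Y$ of $X$, let $M(Y)$ be the subfamily indexed by $p^{-1}(Y)$. Since $\mathbf B$ is pointed, $|M(Y)|$ is canonically a retract of $|M|$.

A map $|M|\to|M'|$ is *$U$-controlled* if its restriction to each $M_i$ factors through $|M'(U[p(i)])|$. A morphism $M\to M'$ is a map $|M|\to|M'|$ which is controlled by some entourage. The group acts by $gM:=((gM_i)_i,g\circ p)$.

Let $L$ be a normal subgroup of $G$.

**Definition 3.2.** The objects of $\mathbf V^L_{\mathbf B}(X)$ are the $X$-controlled $\mathbf B$-objects $M$ equipped with isomorphisms $\rho_l:lM\to M$ for $l$ in $L$. These are required to be controlled by the diagonal and to satisfy $\rho_{ll'}=\rho_l\circ l(\rho_{l'})$. Morphisms must commute with the $\rho_l$.

This is a coefficient category, with coproducts given by disjoint unions of families. The group $G$ acts on it, with $gM$ carrying the isomorphisms $g(\rho_{g^{-1}lg})$. A morphism $f:X\to X'$ induces an equivariant functor $f_*$ by composing $p$ with $f$. For invariant $Y$ we have $M\cong M(Y)\sqcup M(X\setminus Y)$ in $\mathbf V^L_{\mathbf B}(X)$.

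The functor $M\mapsto|M|$ is faithful. Naturality and cocycle conditions can therefore be checked on underlying objects.

### 3.3 The coarse homology theory

**Definition 3.3.** We set $\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}:=\mathcal U_G\circ\mathrm{St}\circ\mathbf V^L_{\mathbf B}:G\mathbf{BornCoarse}\to\mathcal M_G$.

**Theorem 3.4.** *The functor $\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}$ is an equivariant coarse homology theory.*

The proof consists of Lemmas 3.5–3.8. The first three follow [BC]. The last one is stronger than excision and needs a different argument, since $\mathbf B$ need not be additive. We abbreviate $E:=\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}$ and $\mathbf V:=\mathbf V^L_{\mathbf B}$.

**Lemma 3.5.** *If $D$ is a $G$-set with a fixed point, then $E(D_{max,max}\otimes X)\to E(X)$ is an equivalence.*

*Proof.* The induced functor on $\mathbf V$ is fully faithful, because the control condition does not see $D$. It is essentially surjective, because the projection has a section. ∎

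**Lemma 3.6.** *The functor $E$ is $u$-continuous.*

*Proof.* The category $\mathbf V(X)$ is the filtered union of the $\mathbf V(X_U)$, and $\mathcal U_G\circ\mathrm{St}$ preserves filtered colimits. ∎

**Lemma 3.7.** *The functor $E$ vanishes on flasques.*

*Proof.* The conditions on $f$ ensure that $\Phi(M):=\coprod_{n\in\mathbb N}f^n_*M$ defines an equivariant endofunctor of $\mathbf V(X)$. Since $f$ is close to the identity, we have equivariant isomorphisms $\Phi\cong\mathrm{id}\sqcup f_*\Phi\cong\mathrm{id}\sqcup\Phi$. Now use (2.1). ∎

Let $f:X'\to X$ be a morphism and $\mathcal Y=(Y_j)$ a big family in $X$. Then $\mathcal Y':=(f^{-1}Y_j)$ is a big family in $X'$. We assume:

(a) For some $j_0$, the map $f$ is a bijection over $X\setminus Y_{j_0}$, under which bounded sets correspond.

(b) For every entourage $U$ of $X$ there is $j\ge j_0$ such that $U\cap(X\setminus Y_j)^2$ corresponds to an entourage of $X'$.

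**Lemma 3.8.** *The map $E(X',\mathcal Y')\to E(X,\mathcal Y)$ is an equivalence. In particular, $E$ is excisive.*

*Proof.* Put $\mathbf C(X):=\mathrm{St}\,\mathbf V(X)$ and $\mathbf C(\mathcal Y):=\operatorname{colim}_j\mathbf C(Y_j)$. By Lemma 2.4 the latter is a full subcategory of the former. Hence $E(X,\mathcal Y)\simeq\mathcal U_G(\mathbf C(X)/\mathbf C(\mathcal Y))$, and likewise for $X'$. We show that $f_*$ is an equivalence between the two quotients. For this we may forget the $G$-actions.

For $M'$ in $\mathbf V(X)$ we have a cofibre sequence
$$\operatorname{colim}_jM'(Y_j)\to M'\to\operatorname{colim}_jM'(X\setminus Y_j)$$
in $\mathrm{Ind}\,\mathbf C(X)$. Its first term lies in $\mathrm{Ind}\,\mathbf C(\mathcal Y)$. If $M$ is placed in a member of $\mathcal Y$, then each morphism $M\to J\wedge M'$ becomes zero after projection onto $(J\wedge M')(X\setminus Y_j)$ for large $j$. By Lemma 2.4 the third term is thus right orthogonal to $\mathbf C(\mathcal Y)$. Consequently, for arbitrary $M$, the mapping spectrum from $M$ to $M'$ in the quotient is associated with the $\Gamma$-set
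$$J\mapsto\operatorname{colim}_j\mathrm{Hom}\big(M,(J\wedge M')(X\setminus Y_j)\big)\ .\tag{3.1}$$
The same description holds over $X'$.

Both quotients are generated by the objects placed over $X\setminus Y_{j_0}$. By (a), these objects are the same for $X'$ and $X$. For such objects, $f_*$ is injective on (3.1), since it does not change underlying maps.

For surjectivity, consider a $U$-controlled morphism over $X$. Choose $j$ as in (b), and $j'\ge j$ with $U[Y_j]\subseteq Y_{j'}$. After projection onto the part over $X\setminus Y_{j'}$, the morphism is controlled by $U\cap(X\setminus Y_j)^2$. It is then a morphism over $X'$.

So $f_*$ is fully faithful on generators and its image generates. Hence it is an equivalence. Excision is the case where $f$ is the inclusion of a subspace. ∎

This proves Theorem 3.4. We now compare with [BC]. Let $\mathbf A$ be an additive category with trivial action. Let $G_{can,min}$ be $G$ with the finite subsets as bornology and the coarse structure generated by the orbits of pairs.

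**Lemma 3.9.** *There are natural equivalences*
$$\mathrm{Res}_{1}\mathrm{UK}\mathcal X^{G,G}_{\mathbf A}(X)\simeq\mathrm{UK}\mathcal X^G_{\mathbf A}(X)\ ,\qquad\mathrm{UK}\mathcal X^{G,1}_{\mathbf A}(X)_{hG}\simeq\mathrm{UK}\mathcal X^G_{\mathbf A}(G_{can,min}\otimes X)\ .$$

*Proof.* Equipping $|M|$ with the projections onto the $|M(Y)|$ and with the action $\rho$ identifies $\mathbf V^G_{\mathbf A}(X)$ with the category of the same name in [BC]. The first equivalence follows from Example 2.5.

For the second, send $M$ in $\mathbf V^1_{\mathbf A}(X)$ to $\coprod_ggM$, with $gM$ placed over $\{g\}\times X$. This functor to $\mathbf V^G_{\mathbf A}(G_{can,min}\otimes X)$ is essentially surjective, and it is coherently $G$-invariant by reindexing. The morphisms between the images of $M$ and $M'$ form the group $\bigoplus_g\mathrm{Hom}(M,gM')$. We conclude by (2.2) and Example 2.5. ∎

## 4 The descent principle

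In this section $L$ is trivial and $\mathcal F$ is a family of subgroups of $G$. We consider the equivariant coarse homology theory
$$E_{\mathbf B}:=N_{\mathcal F}\otimes\mathrm{UK}\mathcal X^{G,1}_{\mathbf B}\ .$$
Lemmas 3.5 and 3.8 hold for it as well. For a $G$-set $Z$ we have $\mathbf V^1_{\mathbf B}(Z_{min,max})\simeq\bigoplus_Z\mathbf B$. Hence (2.4) gives
$$E_{\mathbf B}(Z_{min,max})\simeq N_{\mathcal F}\otimes[Z]\otimes\mathcal U_G(\mathrm{St}\,\mathbf B)\simeq0\quad\text{for every $\mathcal F$-set }Z\ .\tag{4.1}$$

### 4.1 Cones

Let $Z$ be a non-empty $\mathcal F$-set. Its *cone* $\mathcal O(Z)$ is obtained from $\mathbb N\times Z$ by collapsing $\{0\}\times Z$ to a point $o$. The distance between $(r,z)$ and $(r',z')$ is $|r-r'|$ if $z=z'$, and $r+r'$ otherwise. We give $\mathcal O(Z)^m$ the maximum metric and the associated coarse structure and bornology.

**Lemma 4.1.** *For every $m$, the inclusion of the base point induces an equivalence $E_{\mathbf B}(*)\to E_{\mathbf B}(\mathcal O(Z)^m)$.*

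*Proof.* For a $G$-bornological coarse space $Y$ consider the projection
$$\mathbb N\otimes Z_{min,max}\otimes Y\to\mathcal O(Z)\otimes Y\ ,$$
where $\mathbb N$ has its metric structures. Let $\mathcal Y:=(B_r\times Y)_r$, with $B_r$ the ball of radius $r$ about $o$. Conditions (a) and (b) of Lemma 3.8 hold, because two points outside $B_r$ at distance at most $r$ lie on the same ray.

The domain of the projection is flasque by the shift on $\mathbb N$. By Lemma 3.5, the members of $\mathcal Y$ have the value $E_{\mathbf B}(Y)$, and their preimages have the value $E_{\mathbf B}(Z_{min,max}\otimes Y)$. Thus Lemma 3.8 gives a fibre sequence
$$E_{\mathbf B}(Y)\to E_{\mathbf B}(\mathcal O(Z)\otimes Y)\to\Sigma E_{\mathbf B}(Z_{min,max}\otimes Y)\ .\tag{4.2}$$

Starting from (4.1), induction on $m$ with (4.2) shows that $E_{\mathbf B}(Z'_{min,max}\otimes\mathcal O(Z)^m)\simeq0$ for all $\mathcal F$-sets $Z'$. Now apply (4.2) to $Y=\mathcal O(Z)^i$ for $0\le i<m$. ∎

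### 4.2 $G$-sets of finite $\mathcal F$-dimension

Let $S$ be a non-empty $G$-set and $T$ a subset of $G$. A map $f$ from a subset $W$ of $S$ to a $G$-set is *$T$-equivariant* if $f(ts)=tf(s)$ whenever $t\in T$ and $s,ts\in W$.

**Definition 4.2.** The $G$-set $S$ has *finite $\mathcal F$-dimension* if there is a number $d$ with the following property. For every finite $T$, the set $S$ is a union of $d$ subsets, each of which admits a $T$-equivariant map with finite image to an $\mathcal F$-set.

Assume that $S$ has finite $\mathcal F$-dimension and that $G$ is finitely generated. Let $|g|$ be the word length for a finite symmetric generating set.

**Lemma 4.3.** *There are an $\mathcal F$-set $Z$ and maps $c_m:S\to X:=\mathcal O(Z)^{2d}$, for $m\in\mathbb N$, such that:*

1. *$c_0$ is constant with value the base point $o$, and every $c_m$ has finite image;*
2. *$\mathrm{dist}(c_m(s),c_{m+1}(s))\le1$;*
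3. *$\mathrm{dist}(gc_m(s),c_m(gs))\le|g|$;*
4. *$\inf_s\mathrm{dist}(c_m(s),o)\to\infty$ as $m\to\infty$.*

*Proof.* For $k\ge1$ apply Definition 4.2 to the ball of radius $2k$ in $G$. We get subsets $W_1,\dots,W_d$ and maps $f_1,\dots,f_d$. By taking a disjoint union, we may assume that all these maps, for all $k$, have the same target $Z$.

Let $\delta_i(s)$ in $\mathbb N\cup\{\infty\}$ be the least $|g|$ with $s\in gW_i$. On $\{\delta_i\le k\}$ put $\bar f_i(gw):=gf_i(w)$, for $w\in W_i$ and $|g|\le k$. This is well defined, since $gw=g'w'$ implies $f_i(w')=g'^{-1}gf_i(w)$. Define
$$\phi_{k,i}:S\to\mathcal O(Z)\ ,\qquad\phi_{k,i}(s):=\begin{cases}(k-\delta_i(s),\bar f_i(s))&\text{if }\delta_i(s)<k\ ,\\ o&\text{otherwise.}\end{cases}$$
This map has finite image. For a generator $t$, the points $t\phi_{k,i}(s)$ and $\phi_{k,i}(ts)$ lie on a common ray, at distance at most $1$. So $\phi_k:=(\phi_{k,i})_i:S\to\mathcal O(Z)^d$ satisfies the estimate in 3. All its values have distance $k$ from the base point, because the $W_i$ cover $S$.

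Let $\tau_j$ act on each factor of $\mathcal O(Z)^d$ by $(r,z)\mapsto(\min(r,j),z)$. It is equivariant and $1$-Lipschitz. Thus the sequence $\alpha_k:=(\tau_0\phi_k,\dots,\tau_k\phi_k)$ leads from the constant map to $\phi_k$ in steps of size at most $1$. Its terms have finite image and satisfy 3.

We concatenate these sequences in $X=\mathcal O(Z)^d\times\mathcal O(Z)^d$. First the left coordinate runs through $\alpha_1$, and then the right one through $\alpha_2$. For $k=3,4,\dots$ in turn, the coordinate which is at $\phi_{k-2}$ runs backwards through $\alpha_{k-2}$ and then forwards through $\alpha_k$. Meanwhile the other coordinate rests at $\phi_{k-1}$, which ensures 4. ∎

Let $\mathbf B:=\mathbf F_*^S$ be the category of $S$-indexed families of finite pointed sets, with $G$ permuting the indices. Put $A_S:=\mathcal U_G(\mathrm{St}\,\mathbf B)$.

**Proposition 4.4.** *We have $N_{\mathcal F}\otimes A_S\simeq0$.*

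*Proof.* Take $X$ and $(c_m)$ from Lemma 4.3. Let $\iota:\mathbf B\to\mathbf V^1_{\mathbf B}(X)$ place an object at $o$. By Lemma 4.1, $\iota$ induces an equivalence $N_{\mathcal F}\otimes A_S\to E_{\mathbf B}(X)$. We show that this map is zero.

For $b$ in $\mathbf B$ and $W\subseteq S$, let $b|_W$ agree with $b$ on $W$ and be trivial elsewhere. Let $\Phi(b)$ be the family indexed by the pairs $(m,x)$ with $x\in c_m(S)$, whose member $b|_{c_m^{-1}(x)}$ is placed at $x$. By properties 1 and 4, this is an $X$-controlled object. Since $c_m(S)$ is finite, we have canonically
$$|\Phi(b)|\cong\coprod_{m\in\mathbb N}b\ .$$
Morphisms in $\mathbf B$ act pointwise on $S$ and so induce maps controlled by the diagonal. We obtain a functor $\Phi:\mathbf B\to\mathbf V^1_{\mathbf B}(X)$ which preserves finite coproducts.

Both $g\Phi(b)$ and $\Phi(gb)$ have the underlying object $\coprod_{\mathbb N}gb$. The identity of this object moves the part indexed by $m$ and $gs$ from $gc_m(s)$ to $c_m(gs)$. By property 3 it is controlled in both directions. These isomorphisms satisfy the cocycle condition, because their underlying maps are identities. Hence $\Phi$ induces a morphism in $\mathbf{Cat}_G$.

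Similarly, the shift $b\sqcup\coprod_{\mathbb N}b\cong\coprod_{\mathbb N}b$ is controlled in both directions, by properties 1 and 2. It is an equivariant isomorphism $\iota\sqcup\Phi\cong\Phi$. Now (2.1) finishes the proof. ∎

### 4.3 Descent

Let $G$ be finitely generated.

**Theorem 4.5.** *Assume:*

1. *$E_{\mathcal F}G$ has a finite-dimensional $G$-CW-model.*
2. *There is a $G$-set $S$ of finite $\mathcal F$-dimension with $S^H\ne\emptyset$ for all $H$ in $\mathcal F$.*

*Then $(G,\mathcal F)$ is split.*

*Proof.* The diagonal $\mathbf F_*\to\mathbf F_*^S$ induces $\eta:\mathbb 1\to A_S$. For $H$ in $\mathcal F$, evaluation at a point of $S^H$ is a left inverse of $\mathrm{Res}_H\eta$. Therefore $\eta\otimes[G/H]\simeq\mathrm{Ind}_H\mathrm{Res}_H\eta$ has a left inverse. Taking sums, so does $\eta\otimes[Z]$ for every $\mathcal F$-set $Z$.

For any $f:N_{\mathcal F}\to\Sigma^i[Z]$, the composition $(\eta\otimes\Sigma^i[Z])\circ f$ factors through $A_S\otimes N_{\mathcal F}$. This object vanishes by Proposition 4.4, so $f\simeq0$. We have shown that $\mathrm{map}(N_{\mathcal F},[Z])\simeq0$.

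The skeleta of a finite-dimensional model give a finite filtration of $P_{\mathcal F}$ whose subquotients have the form $\Sigma^i[Z]$. Hence $\mathrm{map}(N_{\mathcal F},P_{\mathcal F})\simeq0$, and Lemma 2.2 applies. ∎

## 5 Linear groups

We call a group $G$ *split* if $(G,\mathbf{Fin})$ is split. By Proposition 2.3, this property passes to subgroups and to directed unions.

### 5.1 Groups of finite asymptotic dimension

Let $T=T^{-1}$, let $W$ be a subset of a $G$-set, and let $q,q'$ be maps from $W$ to a partially ordered $G$-set.

**Lemma 5.1.** *Assume that $tq(s)\le q'(ts)$ whenever $t\in T$ and $s,ts\in W$. Then $q$ is $T$-equivariant on $\{q=q'\}$.*

*Proof.* If $s$ and $ts$ lie in this subset, then $tq(s)\le q(ts)$ and $t^{-1}q(ts)\le q(s)$. ∎

Let $G$ be a finitely generated group of finite asymptotic dimension whose finite subgroups have order at most $m$.

**Proposition 5.2.** *If $E_{\mathbf{Fin}}G$ has a finite-dimensional model, then $G$ is split.*

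*Proof.* Let $S$ be the set of non-empty subsets of $G$ with at most $m$ elements, with the action by left translation. It is a $\mathbf{Fin}$-set, and every finite subgroup fixes a point of it, namely itself. By Theorem 4.5 it suffices to show that $S$ has finite $\mathbf{Fin}$-dimension.

Let $T$ be the ball of radius $r$, and give $G$ the metric $|xy^{-1}|$. For some $d$ independent of $r$ we can write $G=W_1\cup\dots\cup W_d$, where each $W_i$ is a union of uniformly bounded blocks at mutual distance greater than $2mr$. Choose a point $x_\beta$ in each block $\beta$. If $x$ is within distance $mr$ of the block $\beta$ of $W_i$, put $\psi_i(x):=xx_\beta^{-1}$. The map $\psi_i$ has finite image.

Fix $i$. For $s$ in $S$ meeting $W_i$ and $0\le j\le m$ put
$$q_j(s):=\{\psi_i(x)\mid x\in s,\ \mathrm{dist}(x,W_i)\le jr\}\in S\ .$$
These sets increase with $j$ and have between $1$ and $m$ elements. So $q_j(s)=q_{j+1}(s)$ for some $j<m$. Moreover $tq_j(s)\subseteq q_{j+1}(ts)$ whenever $t\in T$, $j<m$ and both sides are defined. Lemma 5.1 thus gives a cover of $S$ by $dm$ subsets as required. ∎

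**Corollary 5.3.** *Every subgroup of $\mathrm{GL}_n(\mathbb Z)$ is split.*

*Proof.* The finitely generated group $\mathrm{GL}_n(\mathbb Z)$ has finite asymptotic dimension [Ji]. The orders of its finite subgroups are bounded, by Minkowski's theorem. The space of positive definite forms on $\mathbb R^n$ is a finite-dimensional model for $E_{\mathbf{Fin}}$. ∎

### 5.2 Lattices

Let $k$ be a field with a discrete valuation $v$, valuation ring $R$ and uniformizer $\pi$. The residue field is arbitrary. Let $G$ be a finitely generated subgroup of $\mathrm{GL}_n(k)$, and let $S$ be the $G$-set of $R$-lattices in $k^n$. The subgroups of $G$ which stabilize a lattice form a family $\mathcal F_v$. It contains $\mathbf{Fin}$, since a finite sum of lattices is a lattice.

**Proposition 5.4.** *The pair $(G,\mathcal F_v)$ is split.*

The next three lemmas verify the assumptions of Theorem 4.5. The first is the standard contractibility argument for the Bruhat–Tits building.

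**Lemma 5.5.** *The space $E_{\mathcal F_v}G$ has an $n$-dimensional model.*

*Proof.* Consider the simplicial set whose $l$-simplices are the chains of lattices $\Lambda_0\supseteq\dots\supseteq\Lambda_l\supseteq\pi\Lambda_0$. It has dimension $n$. The fixed points of a subgroup $H$ are the chains of $H$-invariant lattices, so there are none unless $H\in\mathcal F_v$.

Suppose that $\Lambda'$ is $H$-invariant, and put $r_j(\Lambda):=\Lambda+\pi^j\Lambda'$. This defines simplicial self-maps of the fixed point set. The simplices
$$(r_j\Lambda_0,\dots,r_j\Lambda_i,r_{j+1}\Lambda_i,\dots,r_{j+1}\Lambda_l)$$
form a homotopy between $r_j$ and $r_{j+1}$. On a finite subcomplex, $r_j$ is the inclusion for $j\gg0$ and constant for $j\ll0$. Hence the fixed point set is contractible. ∎

Put $\Lambda_*:=R^n$ and $S_\varrho:=\{\Lambda\mid\pi^\varrho\Lambda_*\subseteq\Lambda\subseteq\pi^{-\varrho}\Lambda_*\}$ for $\varrho\in\mathbb N$. These sets are infinite in general. Let $T$ be a finite symmetric subset of $G$ containing $1$.

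**Lemma 5.6.** *For some $\varrho$, the set $S$ is a union of $2^n$ subsets, each with a $T$-equivariant map to $S$ whose image lies in $S_\varrho$.*

*Proof.* Choose $r\ge1$ with $T\Lambda_*\subseteq S_r$. For each lattice $\Lambda$ choose a basis $(e_i)$ and integers $a_1\le\dots\le a_n$ such that $(\pi^{a_i}e_i)$ is a basis of $\Lambda_*$. The $a_i=a_i(\Lambda)$ are the exponents of the elementary divisors of $\Lambda_*$ relative to $\Lambda$, and the $a_i(t\Lambda)$ are those of $t^{-1}\Lambda_*$ relative to $\Lambda$. Such exponents are monotone with respect to inclusion. Hence $|a_i(t\Lambda)-a_i(\Lambda)|\le r$ for $t$ in $T$.

Put $u_i:=\lfloor a_i/r\rfloor$, and partition $S$ according to the parities of $u_1,\dots,u_n$. Define
$$b_1:=ru_1\ ,\qquad b_{i+1}:=b_i+r\max(0,u_{i+1}-u_i-2)\ ,\qquad f(\Lambda):=\bigoplus_iR\,\pi^{b_i}e_i\ .$$
Then $0\le a_i-b_i\le2nr$, so $f(\Lambda)\in S_{2nr}$. Since $(u_i)$ is non-decreasing, we also have
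$$b_i-b_j\le r\max(0,u_i-u_j-2)\quad\text{for all }i,j\ .\tag{5.1}$$

Suppose that $\Lambda$ and $t\Lambda$ lie in the same part, with $t\in T$. Their $u_i$ differ by at most one and have the same parity. So they have the same $u_i$ and $b_i$. Let $e'_j$ and $a'_j$ be the data chosen for $t\Lambda$, and write $t^{-1}e'_j=\sum_ih_{ij}e_i$ with $h\in\mathrm{GL}_n(R)$. From $\pi^{a'_j}t^{-1}e'_j\in t^{-1}\Lambda_*\subseteq\pi^{-r}\Lambda_*$ we get
$$v(h_{ij})\ge a_i-a'_j-r\ge r(u_i-u_j-2)\ .$$
Together with $v(h_{ij})\ge0$ and (5.1), this gives $v(h_{ij})\ge b_i-b_j$. The matrix $(\pi^{b_j-b_i}h_{ij})$ is therefore integral, and its determinant is a unit. It expresses a basis of $t^{-1}f(t\Lambda)$ in a basis of $f(\Lambda)$. Hence $f(t\Lambda)=tf(\Lambda)$. ∎

**Lemma 5.7.** *Every $S_\varrho$ is a union of $n+1$ subsets, each with a $T$-equivariant map to $S$ with finite image.*

*Proof.* Let $V_0$ be a basis of $\pi^\varrho\Lambda_*$, and put $V_j:=T^jV_0$. These are increasing finite sets of vectors. For $\Lambda$ in $S_\varrho$ and $j\ge0$ define
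$$q_j(\Lambda):=\sum_{l\ge0}\pi^l\,\big\langle V_{j+(n+1)l}\cap\Lambda\big\rangle_R\ .$$
We have $\pi^\varrho\Lambda_*\subseteq q_j(\Lambda)\subseteq\Lambda$, so this is a lattice. The terms with $l\ge2\varrho$ lie in $\pi^{2\varrho}\Lambda\subseteq\pi^\varrho\Lambda_*$, which is contained in the term with $l=0$. Thus $q_j(\Lambda)$ depends only on the subset $V_{j+2\varrho(n+1)}\cap\Lambda$ of a fixed finite set. Hence $q_j$ has finite image.

The definition gives $tq_j(\Lambda)\subseteq q_{j+1}(t\Lambda)$ whenever $t\in T$ and $\Lambda,t\Lambda\in S_\varrho$. It also gives
$$q_0(\Lambda)\subseteq q_1(\Lambda)\subseteq\dots\subseteq q_{n+1}(\Lambda)\subseteq\pi^{-1}q_0(\Lambda)\ .$$
The module $\pi^{-1}q_0(\Lambda)/q_0(\Lambda)$ has length $n$. So the sets $\{q_j=q_{j+1}\}$ for $0\le j\le n$ cover $S_\varrho$. We conclude by Lemma 5.1. ∎

*Proof of Proposition 5.4.* Pull back the cover of Lemma 5.7 along the maps of Lemma 5.6, and compose the maps. This covers $S$ by $2^n(n+1)$ subsets with $T$-equivariant maps of finite image to the $\mathcal F_v$-set $S$. Hence $S$ has finite $\mathcal F_v$-dimension. Every member of $\mathcal F_v$ fixes a point of $S$. Now use Lemma 5.5 and Theorem 4.5. ∎

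### 5.3 The main theorem

Let $k$ be any field.

**Theorem 5.8.** *Every subgroup $G$ of $\mathrm{GL}_n(k)$ is split.*

*Proof.* By Proposition 2.3 we may assume that $G$ and $k$ are finitely generated. Then $k$ is a finite extension of a purely transcendental extension of its prime field. We restrict scalars, which increases $n$, and adjoin a variable if necessary. So we may assume that $k$ is the fraction field of
$$D=k_0[x_1,\dots,x_e]\ ,\qquad e\ge1\ ,\qquad k_0=\mathbb Z\ \text{ or }\ k_0=\mathbb F_p\ .$$
There is a non-zero $f$ in $D$ with $G\subseteq\mathrm{GL}_n(D[1/f])$.

Consider the valuations given by the prime factors of $f$ in the factorial ring $D$, together with the valuation $-\deg$. Let $\mathcal F'$ be the intersection of the corresponding finitely many families $\mathcal F_v$. By Propositions 5.4 and 2.3(3), the pair $(G,\mathcal F')$ is split.

Let $H$ belong to $\mathcal F'$. There is a $C$ in $\mathbb N$ such that every matrix entry $a$ of an element of $H$ satisfies $v(a)\ge-C$ for all these valuations. Then $f^Ca$ lies in $D$ and has degree at most $C(\deg f+1)$. So the $k_0$-span of $H$ in the matrix algebra is a free $k_0$-module of finite rank. The group $H$ acts faithfully on it by left multiplication. Hence $H$ is finite or embeds in some $\mathrm{GL}_m(\mathbb Z)$. In both cases $H$ is split by Corollary 5.3. We conclude by Proposition 2.3(2). ∎

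Recall the class $\mathcal G$ from the introduction.

**Theorem 5.9.** *Every group in $\mathcal G$ is split. The class $\mathcal G$ contains all elementary amenable groups, all linear groups over commutative rings, and all subgroups of virtually connected Lie groups.*

*Proof.* Let $\mathcal W$ be the class of groups $G$ for which $G\wr\mathfrak S_m:=G^m\rtimes\mathfrak S_m$ is split for all $m\ge1$. We show that $\mathcal G\subseteq\mathcal W$. The class $\mathcal W$ is closed under subgroups and directed unions. It contains $\mathrm{GL}_n(k)$ by Theorem 5.8, since $\mathrm{GL}_n(k)\wr\mathfrak S_m\subseteq\mathrm{GL}_{nm}(k)$.

Suppose that a group $\Gamma$ satisfies the $K$-theoretic Farrell–Jones conjecture for all coefficients in $\mathbf{Cat}_\Gamma$. By [Ef, Sec. 6], $\mathcal M_\Gamma$ is then generated as a localizing subcategory by the motives induced from virtually cyclic subgroups. Tensoring with $N_{\mathbf{VCyc}}$ annihilates these motives, so $N_{\mathbf{VCyc}}\simeq0$. Virtually cyclic groups are linear, and hence $\Gamma$ is split by Theorem 5.8 and Proposition 2.3(2). Since $G\wr\mathfrak S_m$ embeds in the regular wreath product of $G$ with $\mathfrak S_m$, the generators of the second kind lie in $\mathcal W$.

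Next consider an extension $1\to G'\to G\to Q\to1$ with $G'$ and $Q$ in $\mathcal W$. Let $p:G\wr\mathfrak S_m\to Q\wr\mathfrak S_m$ be the projection. The pair $(G\wr\mathfrak S_m,p^*\mathbf{Fin})$ is split by Proposition 2.3(1). If $H$ belongs to $p^*\mathbf{Fin}$, then $H\cap(G')^m$ has some finite index $l$ in $H$. Therefore $H$ embeds in $(G')^m\wr\mathfrak S_l\subseteq G'\wr\mathfrak S_{ml}$, and so it is split. By Proposition 2.3(2), $G$ lies in $\mathcal W$. This proves $\mathcal G\subseteq\mathcal W$.

Finite groups and finitely generated abelian groups are linear. All elementary amenable groups arise from them by extensions and directed unions [Ch], so they lie in $\mathcal G$.

A finitely generated linear group over a commutative ring is linear over a noetherian subring. The nilradical of that subring is nilpotent, and the quotient by it embeds in a finite product of fields. The group is thus an extension, with nilpotent kernel, of a subgroup of a finite product of linear groups over fields. So it lies in $\mathcal G$, and the general case follows by directed unions.

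Finally, the adjoint representation of a connected Lie group has abelian kernel. Hence virtually connected Lie groups, regarded as discrete groups, lie in $\mathcal G$. ∎

By [BKW, Thm. 1.7], the class $\mathcal G$ also contains hyperbolic groups, CAT(0)-groups and mapping class groups. Let $G$ be a split group, for example a member of $\mathcal G$.

**Corollary 5.10.**

1. *There is a decomposition of equivariant coarse homology theories*
$$\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}\simeq\big(P_{\mathbf{Fin}}\otimes\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}\big)\oplus\big(N_{\mathbf{Fin}}\otimes\mathrm{UK}\mathcal X^{G,L}_{\mathbf B}\big)\ .$$
2. *For every localizing invariant $F$ on $\mathbf{Cat}^{perf}_\infty$, the assembly map (1.1) has a left inverse which is natural in the object $\mathbf C$ of $\mathbf{Cat}_G$.*
3. *For every additive category $\mathbf A$, the assembly map*
$$\operatorname*{colim}_{G/H\in G_{\mathbf{Fin}}\mathbf{Orb}}\mathrm{UK}\mathcal X^H_{\mathbf A}(H_{can,min}\otimes X)\to\mathrm{UK}\mathcal X^G_{\mathbf A}(G_{can,min}\otimes X)$$
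*has a left inverse which is natural in the $G$-bornological coarse space $X$.*

*Proof.* For 1, tensor with $\mathbb 1\simeq P_{\mathbf{Fin}}\oplus N_{\mathbf{Fin}}$. Both summands satisfy the axioms, since the tensor product preserves colimits.

For 2, the localizing invariant $\mathbf D\mapsto F((\mathbf D\otimes\mathbf C)_{hG})$ induces a colimit-preserving functor on $\mathcal M_G$, naturally in $\mathbf C$. It sends $[G/H]$ to $F(\mathbf C_{hH})$, and $P_{\mathbf{Fin}}\to\mathbb 1$ to (1.1). Apply it to a left inverse of the latter morphism.

Assertion 3 is the case $F=\mathcal U_{loc}$ and $\mathbf C=\mathrm{St}\,\mathbf V^1_{\mathbf A}(X)$ of assertion 2, with the terms identified by Lemma 3.9. ∎
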